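\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{questintro}[thmintro]{Question}

\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm d}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Comm}{\operatorname{Comm}}

\title[ME-superrigid hyperbolic groups]{Hyperbolic groups can be superrigid for measure equivalence}
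\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-elementary, torsion-free, Gromov-hyperbolic groups $G$ which are superrigid for measure equivalence: every countable group that is measure equivalent to $G$ maps to $G$ with finite kernel and finite-index image. No integrability is assumed. It follows that every free, ergodic, probability measure preserving action of $G$ is determined, up to finite groups, by its orbit equivalence relation, and even by its von Neumann algebra. Every torsion-free hyperbolic group is a quasiconvex subgroup of such a $G$.

Our groups are HNN extensions of Kazhdan quotients of a free group, whose kernels act by large translations on a graph of subtrees. The main step is an analogue of Ivanov's theorem for these quotients.
\end{abstract}

\maketitle

\section*{Introduction}
Measure equivalence is Gromov's measurable counterpart of quasi-isometry. A \emph{coupling} of two countable groups $G$ and $\Gamma$ is a non-zero, standard, $\sigma$-finite measure space with a measure preserving action of $G\times\Gamma$, such that each factor acts freely with a fundamental domain of finite measure. The groups are \emph{measure equivalent} if they admit a coupling. This happens whenever they are \emph{weakly commensurable}, that is, isomorphic up to finite-index subgroups and finite kernels. We call $G$ \emph{superrigid} if it is measure equivalent to no other groups than these.

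After Furman's work on higher rank lattices \cite{Fur99a,Fur99b}, Kida proved that non-exceptional mapping class groups are superrigid \cite{Kid10}. Later examples include certain amalgams of higher rank lattices \cite{Kid11}, $\Out(F_n)$ for $n\ge3$ \cite{GH}, and many generalised Higman groups \cite{HH}. None of these groups is hyperbolic. Indeed, the proofs exploit either higher rank superrigidity or large normalisers of amenable subgroups, and hyperbolic groups offer neither.

The most familiar hyperbolic groups are not superrigid. Non-abelian free groups of finite rank are measure equivalent to hyperbolic surface groups, and uniform lattices in a rank one Lie group are measure equivalent to non-uniform ones. Rigidity theorems in this setting have restricted either the coupling or the action. Bader, Furman, and Sauer treat \emph{integrable} couplings of real hyperbolic lattices \cite{BFS}, while the theorems of Popa \cite{Pop07} and Ioana \cite{Ioa11} apply to \emph{Bernoulli} actions of hyperbolic groups with property (T). To the best of our knowledge, it has remained open whether any infinite hyperbolic group is superrigid. In this paper we show that such groups exist.

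\subsection*{Rigidity results}
Our main result is the following.

\begin{thmintro}[Measure equivalence rigidity]\label{thmintro:me}
Every torsion-free hyperbolic group $H$ is a quasiconvex subgroup of a non-elementary, torsion-free hyperbolic group $G$ with the following property. If a countable group $\Gamma$ is measure equivalent to $G$, then there is a homomorphism $\Gamma\to G$ with finite kernel and finite-index image.
\end{thmintro}

\noindent The groups we construct are rigid in two further senses. Below, an \emph{action} is an essentially free, ergodic, measure preserving action of a countable group on a standard probability space. Two actions are \emph{(stably) orbit equivalent} if their orbit relations are isomorphic (after restriction to sets of positive measure). They are \emph{$W^*$-equivalent} if their crossed product von Neumann algebras are isomorphic.

\begin{thmintro}[Rigidity of actions]\label{thmintro:actions}
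The group $G$ in Theorem~\ref{thmintro:me} can be chosen so that the following holds for all actions $G\acts X$ and $\Gamma\acts Y$.
\begin{enumerate}
\item If the actions are stably orbit equivalent or $W^*$-equivalent, then there is a homomorphism $\rho\colon\Gamma\to G$, with finite kernel and finite-index image, such that $G\acts X$ is induced from $\rho(\Gamma)\acts Y/\ker\rho$.
\item If the actions are orbit equivalent or $W^*$-equivalent, and every finite-index subgroup of $G$ is ergodic on $X$, then the actions are conjugate through an isomorphism $\Gamma\cong G$.
\end{enumerate}
\end{thmintro}

\noindent In particular, every weakly mixing action of $G$ is $W^*$-superrigid. Groups all of whose actions are virtually $W^*$-superrigid were found in \cite{HPV,CIK}, and those are not hyperbolic either. To pass from von Neumann algebras to orbit relations we use the theorem of Popa and Vaes on uniqueness of Cartan subalgebras \cite{PV}.

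\begin{thmintro}[Algebraic rigidity]\label{thmintro:alg}
For the same $G$, conjugation gives isomorphisms $G\cong\Aut(G)\cong\Comm(G)$, where $\Comm(G)$ is the abstract commensurator.
\end{thmintro}

\subsection*{Large translation quotients}
Our starting point is an idea of Mangioni \cite{Man}. If a normal subgroup of a mapping class group moves every vertex of the curve graph far enough, then small subgraphs of the quotient graph can be lifted. He deduces that the quotient inherits Ivanov's theorem \cite{Iva}, according to which automorphisms of the curve graph are induced by mapping classes, and from this he derives quasi-isometric and algebraic rigidity.

We apply this idea to a free group $F$, acting on a graph $\B$ which records the intersections among certain subtrees of a tree. The requirement of large translation leaves so much freedom that the quotient $R=F/N$ can be made hyperbolic with property (T); the precise conditions are in Convention~\ref{conv}. We then let $G$ be a multiple HNN extension of $R$ over vertex stabilisers of $\B/N$. Let $T$ be its Bass--Serre tree, and let $\Delta$ be the graph with the same vertices as $T$, in which two vertices are adjacent if their stabilisers intersect non-trivially.

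\begin{thmintro}[{Combinatorial rigidity, see Theorems~\ref{thm:link} and~\ref{thm:ivanov}}]\label{thmintro:comb}
Suppose that $R=F/N$ satisfies Convention~\ref{conv}. Then $\Aut(\B/N)=R$, and every automorphism of $T$ which preserves $\Delta$ is induced by a unique element of $G$.
\end{thmintro}

\subsection*{Sketch of proofs}
\subsubsection*{Combinatorial rigidity}
By lifting to the tree, we see that the maximal cliques of $\B/N$ are the vertices of a covering of a finite graph, with deck group $R$. The sizes of the intersections of these cliques recover the covering, so $\Aut(\B/N)=R$. The neighbours of a vertex of $T$ span a copy of $\B/N$ in $\Delta$. Hence an automorphism of $T$ preserving $\Delta$ agrees with an element of $G$ around each vertex. We choose the HNN extension so that some segments of length $3$ have non-trivial stabiliser, which forces these elements to coincide. No segment of length $4$ does, and this makes $G$ hyperbolic.

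\subsubsection*{Measure equivalence rigidity}
By a theorem of Adams and Spatzier \cite{AS}, cocycles of Kazhdan groups are elliptic on trees. As in \cite{Kid11}, it follows that almost every point of a coupling of $G$ with itself determines an automorphism of $T$. Poincar\'e recurrence shows that this automorphism preserves $\Delta$, so it is an element of $G$. An argument of Furman \cite{Fur99a} then handles couplings of $G$ with arbitrary groups.

\subsection*{Comparison with amalgams of higher rank lattices}
The closest earlier work is Kida's \cite{Kid11}, from which we take the method for recognising vertex groups. To single out the group among all automorphisms of its tree, Kida uses the rigidity of the vertex groups, which in his examples are higher rank lattices. We know nothing about the measure equivalence class of $R$ beyond property (T). The rigidity comes instead from the pattern in which the edge groups overlap, and this pattern is the new ingredient.

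\subsection*{Outline of the paper}
In Section~\ref{sec:setting} we define $\B$ and its large translation quotients. Section~\ref{sec:comb} constructs $G$ and proves Theorem~\ref{thmintro:comb}. Section~\ref{sec:trees} extracts tree automorphisms from couplings. In Section~\ref{sec:me} we combine the two to obtain the rigidity properties of $G$. Section~\ref{sec:examples} shows that the required quotients exist, using a theorem of Minasyan \cite{Min}, and completes the proofs of Theorems~\ref{thmintro:me} to~\ref{thmintro:alg}. Section~\ref{sec:questions} contains two questions.

\section{Large translation quotients}\label{sec:setting}
\noindent Throughout, stabilisers are denoted by subscripts.

\subsection{The block graph}
Let $\Theta$ be the complete graph on four vertices, with edges $\eps_1,\ldots,\eps_6$, and set $m_k=2k+2$. Let $I$ be the set of pairs $i=(k,l)$ with $1\le k\le 6$ and $l\in\Z/m_k\Z$, so that $|I|=54$. For such a pair write
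$$\eps(i)=\eps_k,\qquad i^+=(k,l+1),\qquad \bar\imath=(k,l+m_k/2).$$
Then $i\mapsto\bar\imath$ is an involution without fixed points, and $i,i^+,i^{++}$ are distinct. Two distinct indices $i,j$ are \emph{linked} if $\eps(i)\cap\eps(j)\neq\emptyset$. For instance, $i$ and $i^+$ are linked.

We build a finite graph $Z$ by attaching oriented loops to the vertices of $\Theta$.
\begin{itemize}
\item For each linked pair $\{i,j\}$, attach one \emph{shared} loop $c_{ij}$ at a vertex of $\eps(i)\cap\eps(j)$. This loop \emph{belongs} to both $i$ and $j$.
\item For each $i$, attach \emph{private} loops at an endpoint of $\eps(i)$, belonging to $i$ only, until exactly $108$ loops belong to $i$.
\end{itemize}
At most $53$ of the loops belonging to $i$ are shared, so more than half are private. Let $Z_i$ be the union of $\eps(i)$ and the loops belonging to $i$. Let $F=\pi_1(Z)$, a free group acting on the universal cover $\wt Z$.

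\begin{defn}[Block graph]
A \emph{block of type $i$} is a connected component of the preimage of $Z_i$ in the tree $\wt Z$. The \emph{block graph} $\B$ has the blocks as vertices, and two distinct blocks are adjacent if they intersect.
\end{defn}

\noindent The group $F$ acts on $\B$, transitively on the blocks of each type. Fix a block $\beta_i$ of type $i$, and let $A_i=F_{\beta_i}$. Choosing a lift of $\eps(i)$ in $\beta_i$ identifies $A_i$ with $\pi_1(Z_i)$. So $A_i$ is free, with a basis $L_i$ given by the loops belonging to $i$. When $c_{ij}$ is used as a group element, it denotes the corresponding element of $L_i$.

\begin{lem}\label{lem:stab_up}
Disjoint blocks have stabilisers with trivial intersection. If a block $\beta$ of type $j$ is adjacent to $\beta_i$, then $i$ and $j$ are linked, and $A_i\cap F_\beta$ is an $A_i$-conjugate of $\langle c_{ij}\rangle$. Every such conjugate arises in this way.
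\end{lem}

\begin{proof}
A non-trivial element of $F$ has an axis in $\wt Z$, which lies in every invariant subtree. This gives the first statement. Distinct blocks of the same type are disjoint, so in the second statement $i$ and $j$ are linked. The intersection $\beta_i\cap\beta$ of two subtrees is connected, hence it is a component of the preimage of $Z_i\cap Z_j$. Its stabiliser is $A_i\cap F_\beta$. Since $Z_i\cap Z_j$ is connected and its only cycle is $c_{ij}$, the stabilisers of the components inside $\beta_i$ are exactly the $A_i$-conjugates of $\langle c_{ij}\rangle$.
\end{proof}

\noindent For a vertex $x$ of $\wt Z$, let $\K_x$ be the set of blocks containing $x$.

\begin{lem}\label{lem:cliques}
The map $x\mapsto\K_x$ is a bijection from the vertices of $\wt Z$ to the maximal cliques of $\B$. Moreover:
\begin{enumerate}
\item\label{item:count} If $x\neq y$ are joined by a lift of $\eps_k$, then $|\K_x\cap\K_y|=m_k$. For all other pairs $x\ne y$ we have $|\K_x\cap\K_y|\le2$.
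\item\label{item:single} For every block $\beta$ there are $x,y$ such that $\K_x\cap\K_y=\{\beta\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\K_x\cap\K_y$ consists of the blocks containing the segment $[x,y]$. A lift of a private loop, of a shared loop, or of $\eps_k$ lies in exactly $1$, $2$, or $m_k$ blocks, respectively. A segment of length at least $2$ which contains no lift of a loop passes over two different edges of $\Theta$, so it lies in no block. This proves~\eqref{item:count}. For~\eqref{item:single}, take the endpoints of a lift of a private loop in $\beta$.

A clique contains at most one block of each type, so it is finite. By Helly's property for subtrees, it is contained in some $\K_x$. Finally, $|\K_x|\ge 4+6+8>14\ge|\K_x\cap\K_y|$ for $x\neq y$, so no $\K_x$ is contained in another.
\end{proof}

\subsection{Lifts and projections}
Let $N\unlhd F$. The vertices of the quotient graph $\B/N$ are the $N$-orbits of blocks, and two orbits are adjacent if they have adjacent representatives. Let $\pi\colon\B\to\B/N$ be the projection.

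\begin{conv}\label{conv}
We consider quotients $\phi\colon F\to R=F/N$ with the following properties.
\begin{enumerate}[(a)]
\item\label{c:lt} (Large translation) We have $\dist_\B(\beta,n\beta)\ge4$ for every block $\beta$ and every $n\in N-\{1\}$.
\item\label{c:conj} If each of $a,a'\in F$ stabilises some block, and $\phi(a)=\phi(a')$, then $a=na'n^{-1}$ for some $n\in N$.
\item\label{c:gen} The subgroup $\pi_1(\Theta)\le F$ surjects onto $R$.
\item\label{c:hyp} The group $R$ is torsion-free, hyperbolic, and has property (T), and each $\phi(A_i)$ is quasiconvex in $R$.
\end{enumerate}
\end{conv}

\noindent We fix such a quotient until the end of Section~\ref{sec:me}. By~\ref{c:lt}, $\phi$ is injective on block stabilisers, and we identify $A_i$ with its image. Note that $R_{\pi(\beta)}=\phi(F_\beta)$, so the vertex set of $\B/N$ is $\bigsqcup_i R/A_i$. The next lemma is our version of \cite[Lemma 1.3]{Man}. The \emph{star} of a vertex is the subgraph spanned by it and its neighbours.

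\begin{lem}[Stars lift]\label{lem:lift}
The graph $\B/N$ has no loops, and $\pi$ maps the star of each block $\beta$ isomorphically onto the star of $\pi(\beta)$.
\end{lem}

\begin{proof}
Distinct blocks in the same $N$-orbit are at distance at least $4$. So there are no loops, and $\pi$ is injective on the star. Every neighbour of $\pi(\beta)$ has a representative adjacent to $\beta$. Finally, let $\beta',\beta''$ be in the star of $\beta$ and have adjacent images. Then $\beta'$ is adjacent to $n\beta''$ for some $n\in N$. Thus $\dist_\B(\beta'',n\beta'')\le3$, and $n=1$.
\end{proof}

\begin{lem}\label{lem:stab_down}
Two distinct vertices of $\B/N$ are adjacent if and only if their stabilisers in $R$ intersect non-trivially. If $\beta,\beta'$ are adjacent blocks, then
$$R_{\pi(\beta)}\cap R_{\pi(\beta')}=\phi(F_\beta\cap F_{\beta'}).$$
\end{lem}

\begin{proof}
Suppose that $r\neq1$ fixes $\pi(\beta)\ne\pi(\beta')$. Write $r=\phi(a)=\phi(a')$, with $a\in F_\beta$ and $a'\in F_{\beta'}$. By~\ref{c:conj}, $a$ also stabilises $n\beta'$ for some $n\in N$. By Lemma~\ref{lem:stab_up}, the blocks $\beta$ and $n\beta'$ are adjacent, hence so are $\pi(\beta)$ and $\pi(\beta')$. If $\beta'$ was already adjacent to $\beta$, then $n\beta'=\beta'$ by Lemma~\ref{lem:lift}, and $r\in\phi(F_\beta\cap F_{\beta'})$. The opposite inclusion is clear, and $\phi(F_\beta\cap F_{\beta'})$ is infinite cyclic by Lemma~\ref{lem:stab_up}.
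\end{proof}

\section{Combinatorial rigidity}\label{sec:comb}
\noindent We first treat the vertex group, and then the HNN extension.

\begin{thm}\label{thm:link}
The natural map $R\to\Aut(\B/N)$ is an isomorphism.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:cliques} and~\ref{lem:lift}, the maximal cliques of $\B/N$ are the sets $\pi(\K_x)$. Suppose that $\pi(\K_x)$ and $\pi(\K_y)$ intersect. After replacing $y$ by an $N$-translate, $\K_x$ and $\K_y$ share a block, and so both lie in its star. Then $\pi$ is injective on $\K_x\cup\K_y$, and
\begin{equation}\label{eq:cap}
\pi(\K_x)\cap\pi(\K_y)=\pi(\K_x\cap\K_y).
\end{equation}
It follows that $x\mapsto\pi(\K_x)$ induces an $R$-equivariant bijection from the vertices of $\wt Z/N$ to the maximal cliques of $\B/N$. Moreover, by Lemma~\ref{lem:cliques}\eqref{item:count}, two distinct vertices of $\wt Z/N$ are joined by a lift of $\eps_k$ exactly when their cliques share $m_k$ elements.

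Let $\ov\Theta$ be the preimage of $\Theta$ in $\wt Z/N$. It contains all the vertices, and it is connected by~\ref{c:gen}. Thus $\ov\Theta\to\Theta$ is a connected regular covering with deck group $R$.

An automorphism $f$ of $\B/N$ permutes the maximal cliques. As the numbers $m_k$ are distinct, it induces an automorphism of $\ov\Theta$ sending lifts of $\eps_k$ to lifts of $\eps_k$, for every $k$. A vertex of $\Theta$ is determined by the edges incident to it, so this automorphism is a deck transformation $r\in R$. Hence $r^{-1}f$ preserves every maximal clique. By Lemma~\ref{lem:cliques}\eqref{item:single} and~\eqref{eq:cap}, every vertex of $\B/N$ is the intersection of two maximal cliques, so $f=r$. Injectivity holds because $R$ acts freely on the vertices of $\ov\Theta$.
\end{proof}

\subsection{The HNN extension}
Call $c_{ii^+}$ the \emph{special} loop of $L_i$. Choose bijections $\theta_i\colon L_i\to L_{\bar\imath}$, with $\theta_{\bar\imath}=\theta_i^{-1}$, such that:
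\begin{itemize}
\item $\theta_i$ sends the special loop of $L_i$ to the special loop of $L_{\bar\imath}$;
\item $\theta_i$ sends every other shared loop to a private loop.
\end{itemize}
This is possible because more than half of the loops are private, and because $\theta_i^{-1}$ satisfies the two conditions as soon as $\theta_i$ does. Extend $\theta_i$ to an isomorphism $A_i\to A_{\bar\imath}$, and set
$$G=\left\langle R,\ t_i\ (i\in I)\ \middle|\ t_{\bar\imath}=t_i^{-1},\ \ t_i^{-1}at_i=\theta_i(a)\ \ (a\in A_i)\right\rangle.$$
This is an HNN extension of $R$ with $27$ stable letters. It acts without inversions on its Bass--Serre tree $T$, transitively on the vertex set $V$. Let $o$ be the vertex with stabiliser $R$. An oriented edge has \emph{type} $i$ if it is a translate of $(o,t_io)$, and then its reverse has type $\bar\imath$. The stabiliser of $(o,t_io)$ is $A_i$. So the neighbours of $o$ are identified $R$-equivariantly with the vertices of $\B/N$, with $t_io$ corresponding to $\pi(\beta_i)$.

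\begin{lem}\label{lem:segments}
The pointwise stabiliser of a segment of $T$ is non-abelian free if the segment has length $1$, trivial or infinite cyclic if it has length $2$, and trivial if it has length $4$.
\end{lem}

\begin{proof}
The first claim is clear, and the second follows from Lemmas~\ref{lem:stab_up} and~\ref{lem:stab_down}.

Suppose that $g\neq1$ fixes a segment $v_0v_1v_2v_3$. We may assume that $v_1=o$ and $v_2=t_io$. Let $j$ and $j'$ be the types of $(v_1,v_0)$ and $(v_2,v_3)$. By the same two lemmas, $g$ is conjugate in $A_i$ to a power of $c_{ij}$, and $\theta_i(g)=t_i^{-1}gt_i$ is conjugate in $A_{\bar\imath}$ to a power of $c_{\bar\imath j'}$. Non-trivial powers of distinct basis elements are not conjugate, so $\theta_i(c_{ij})=c_{\bar\imath j'}$. Both loops are shared, hence both are special. Thus $j=i^+$ and $j'=\bar\imath^{\,+}$.

Now suppose that $g\ne1$ fixes a segment $v_0v_1v_2v_3v_4$, and let $k,k'$ be the types of $(v_2,v_1)$ and $(v_2,v_3)$. The above, applied to the two subsegments of length $3$, gives $k'=k^+$ and $k=k'^{\,+}$. This contradicts $k^{++}\neq k$.
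\end{proof}

\begin{cor}\label{cor:hyp}
The group $G$ is non-elementary, torsion-free, and hyperbolic, and $R$ is quasiconvex in $G$.
\end{cor}

\begin{proof}
We use the acylindrical case of the Bestvina--Feighn combination theorem \cite{BF}, in the form of \cite[Theorem 1.2]{Kap}. Consider a finite graph of hyperbolic groups with quasiconvex edge groups, such that all segments of some fixed length in the Bass--Serre tree have trivial stabiliser. Then its fundamental group is hyperbolic, and the vertex groups are quasiconvex. The hypotheses hold by~\ref{c:hyp} and Lemma~\ref{lem:segments}. Elements of finite order fix a vertex of $T$, so they are trivial, and $G$ contains the non-abelian free groups $A_i$.
\end{proof}

\subsection{Automorphisms of the tree}
Let $\Delta$ be the graph with vertex set $V$ in which $u\neq v$ are adjacent if $G_u\cap G_v\neq\{1\}$. Let $\Aut(T,\Delta)$ be the group of permutations of $V$ that are automorphisms of both $T$ and $\Delta$.

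\begin{thm}[Combinatorial rigidity]\label{thm:ivanov}
The natural map $G\to\Aut(T,\Delta)$ is an isomorphism.
\end{thm}

\begin{proof}
An element fixing two distinct $T$-neighbours of $o$ also fixes $o$. So, by Lemma~\ref{lem:stab_down}, the $T$-neighbours of $o$ span a copy of $\B/N$ in $\Delta$. Let $f\in\Aut(T,\Delta)$. By Theorem~\ref{thm:link} and transitivity on $V$, for every $v\in V$ there is a unique $g_v\in G$ which agrees with $f$ on $v$ and on its $T$-neighbours. It suffices to prove that $g_v=g_w$ whenever $v$ and $w$ are adjacent in $T$.

Composing $f$ on both sides with elements of $G$, we may assume that $v=o$, $w=t_io$, and $g_v=1$. Then $a=g_w$ fixes $v$ and $w$, so $a\in A_i$. Let $C=\langle c_{ii^+}\rangle\le A_i$. By Lemmas~\ref{lem:stab_up} and~\ref{lem:stab_down}, there is a neighbour $v'\neq w$ of $v$ with $G_{v'}\cap A_i=C$. Since $\theta_i$ matches the special loops, there is also a neighbour $w'\neq v$ of $w$ with $G_{w'}\cap A_i=C$.

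For every $b\in A_i$, the vertices $bv'$ and $bw'$ are adjacent in $\Delta$. Hence so are their images $bv'$ and $abw'$ under $f$. An element fixing these two vertices fixes the edge between $v$ and $w$, so it lies in $A_i$. Therefore
$$bCb^{-1}\cap(ab)C(ab)^{-1}\neq\{1\}.$$
The free factor $C$ is malnormal in $A_i$, so $b^{-1}ab\in C$. Taking first $b=1$ and then any $b\notin C$, we find that $a\in C\cap bCb^{-1}=\{1\}$.
\end{proof}

\section{Couplings of groups acting on trees}\label{sec:trees}
\noindent In this section, $G$ denotes any countable torsion-free group acting without inversions on a tree $T$ with countable vertex set $V$. We define $\Delta$ and $\Aut(T,\Delta)$ as above, and we assume the following.

\begin{ass}\label{ass1}
Every vertex stabiliser has property (T).
\end{ass}

\begin{ass}\label{ass2}
If $v\neq v'$, then $G_v\cap G_{v'}$ has infinite index in $G_v$.
\end{ass}

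\begin{ass}\label{ass3}
If $u,v$ are adjacent in $T$ and $w\notin\{u,v\}$, then $G_u\cap G_v\cap G_w$ has infinite index in $G_u\cap G_v$.
\end{ass}

\noindent Fix a coupling $(\Omega,\mu)$ of $G$ with itself. The first lemma is the theorem of Adams and Spatzier \cite{AS}. We include a proof, since we do not assume ergodicity.

\begin{lem}\label{lem:AS}
For every $v\in V$ there is a measurable map $\psi_v\colon\Omega\to V$ such that $\psi_v((g,h)\omega)=h\psi_v(\omega)$ for all $g\in G_v$, all $h\in G$, and almost all $\omega$.
\end{lem}

\begin{proof}
Let $X$ be a fundamental domain for the second factor, and normalise $\mu(X)=1$. Fix $o\in V$, and define $p\colon\Omega\to V$ by $p((1,h)x)=ho$ for $x\in X$.

For $t>0$ the kernel $e^{-t\dist_T}$ on $V$ is positive definite (see \cite[Section 2.3 and Appendix C]{BHV}). So there are a unitary representation $\mathcal H_t$ of $G$ and an equivariant family of unit vectors $(\xi_u)_{u\in V}$ with $\langle\xi_u,\xi_w\rangle=e^{-t\dist_T(u,w)}$. Consider the Hilbert space of measurable maps $\eta\colon\Omega\to\mathcal H_t$ which are equivariant for the second factor and square-integrable on $X$. The group $G_v$ acts on it unitarily through the first factor. The unit vector $\eta_t(\omega)=\xi_{p(\omega)}$ satisfies
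$$\langle g\eta_t,\eta_t\rangle=\int_X e^{-t\dist_T(p((g^{-1},1)x),\,p(x))}\,d\mu(x)\longrightarrow1\quad\text{as }t\to0,$$
for every $g\in G_v$. Given $\delta>0$, property (T) therefore yields $t>0$ and a $G_v$-invariant $\eta$ with $\|\eta-\eta_t\|\le\delta$.

Let $S(\omega)=\{u\in V:\|\eta(\omega)-\xi_u\|<1/2\}$. This set has diameter at most $(\log2)/t$, and $S((g,h)\omega)=hS(\omega)$ for $g\in G_v$ and $h\in G$. When it is non-empty, its circumcentre is a vertex or the midpoint of an edge. In the second case, choose an endpoint by means of a $G$-invariant orientation of $T$. This defines $\psi_v$ on a $(G_v\times G)$-invariant set, whose complement meets $X$ in measure at most $4\delta^2$. Now let $\delta=1/n$, and at each point use the least $n$ for which the map is defined.
\end{proof}

\begin{prop}\label{prop:coupling}
Under Assumptions~\ref{ass1}--\ref{ass3}, there is a map $\Phi\colon\Omega\to\Aut(T,\Delta)$ such that $\omega\mapsto\Phi(\omega)(w)$ is measurable for every $w\in V$, and
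$$\Phi((g,h)\omega)=g\,\Phi(\omega)\,h^{-1}$$
for all $g,h\in G$ and almost all $\omega$.
\end{prop}

\begin{proof}
Let $\psi_v$ be as in Lemma~\ref{lem:AS}. Exchanging the two factors, we also get maps $\chi_w\colon\Omega\to V$ with $\chi_w((g,h)\omega)=g\chi_w(\omega)$ for $g\in G$ and $h\in G_w$. We discard an invariant null set, so that these identities hold everywhere.

Call $(g,h)$ a \emph{return} of $U\subseteq\Omega$ if $(g,h)U\cap U\neq\emptyset$. We use three facts.
\begin{enumerate}[(i)]
\item\label{f:1} If $\psi_v\equiv w$ on $U$, and $(g,h)$ is a return of $U$ with $g\in G_v$, then $h\in G_w$.
\item\label{f:2} If $\chi_w\equiv v$ on $U$, and $(g,h)$ is a return of $U$ with $h\in G_w$, then $g\in G_v$.
\item\label{f:3} If $\mu(U)>0$ and $M'$ has infinite index in $M\le G$, then $U$ has a return $(g,h)$ with $g\in M-M'$.
\end{enumerate}
The first two are immediate. For the third, let $\ov U$ be the image of $U$ in the finite measure space $\Omega/(1\times G)$, and choose $g_1,g_2,\ldots\in M$ in distinct left cosets of $M'$. Two of the sets $g_n\ov U$ intersect, say $g_n\ov U$ and $g_{n'}\ov U$, and we take $g=g_n^{-1}g_{n'}$.

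Define $\Psi_\omega(v)=\psi_v(\omega)$ and $\Phi_\omega(w)=\chi_w(\omega)$. Since $V$ is countable, in each claim below it is enough to rule out a failure on a set $U$ of positive measure where the relevant maps are constant. The two factors play symmetric roles, so what we prove for $\Psi_\omega$ also holds for $\Phi_\omega$.

\begin{claim}
Almost everywhere, $\Psi_\omega$ and $\Phi_\omega$ are mutually inverse.
\end{claim}

Suppose that $\psi_v\equiv w$ and $\chi_w\equiv v'\neq v$ on $U$. By Assumption~\ref{ass2} and~\ref{f:3}, there is a return $(g,h)$ with $g\in G_v-G_{v'}$. Then $h\in G_w$ by~\ref{f:1}, and so $g\in G_{v'}$ by~\ref{f:2}, a contradiction.

\begin{claim}
Almost everywhere, $\Psi_\omega$ preserves adjacency in $T$.
\end{claim}

Let $u,v$ be adjacent, and suppose that $\psi_u\equiv u'$ and $\psi_v\equiv v'$ on $U$, where $u',v'$ are not adjacent. By the first claim $u'\neq v'$, so there is a vertex $w'$ strictly between them. Shrinking $U$, we may assume that $\chi_{w'}\equiv w$, and $w\notin\{u,v\}$ by the first claim. By Assumption~\ref{ass3} and~\ref{f:3}, there is a return $(g,h)$ with $g\in(G_u\cap G_v)-G_w$. Then $h\in G_{u'}\cap G_{v'}\subseteq G_{w'}$ by~\ref{f:1}, and so $g\in G_w$ by~\ref{f:2}, a contradiction.

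\begin{claim}
Almost everywhere, $\Psi_\omega$ preserves adjacency in $\Delta$.
\end{claim}

Let $u,v$ be adjacent in $\Delta$, and suppose that $\psi_u\equiv u'$ and $\psi_v\equiv v'$ on $U$. Shrinking $U$, we may assume that it lies in a fundamental domain for the first factor. As $G$ is torsion-free, $G_u\cap G_v$ is infinite, so by~\ref{f:3} there is a return $(g,h)$ with $1\neq g\in G_u\cap G_v$. Then $h\neq1$ by the choice of $U$, and $h\in G_{u'}\cap G_{v'}$ by~\ref{f:1}. So $u'$ and $v'$ are adjacent in $\Delta$.

\medskip
Thus $\Phi_\omega\in\Aut(T,\Delta)$ almost everywhere. By construction $\Phi_{(g,1)\omega}=g\Phi_\omega$ and $\Psi_{(1,h)\omega}=h\Psi_\omega$. Inverting the second identity gives $\Phi_{(1,h)\omega}=\Phi_\omega h^{-1}$, so we can set $\Phi(\omega)=\Phi_\omega$.
\end{proof}

\section{Measure equivalence rigidity}\label{sec:me}
\noindent We return to the HNN extension $G$ of Section~\ref{sec:comb}. By Corollary~\ref{cor:hyp}, non-trivial elements of $G$ have cyclic centralisers, and hence infinite conjugacy classes.

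\begin{thm}\label{thm:taut}
For every coupling $\Omega$ of $G$ with itself, there is a measurable map $\Phi\colon\Omega\to G$ such that $\Phi((g,h)\omega)=g\Phi(\omega)h^{-1}$ for all $g,h\in G$ and almost all $\omega$.
\end{thm}

\begin{proof}
Assumption~\ref{ass1} holds by~\ref{c:hyp}. The intersection of two distinct vertex stabilisers lies in an edge stabiliser, which is non-abelian free and so cannot have finite index in a Kazhdan group. This gives Assumption~\ref{ass2}. In Assumption~\ref{ass3}, the group $G_u\cap G_v\cap G_w$ fixes a segment of length $2$. By Lemma~\ref{lem:segments} it is cyclic, while $G_u\cap G_v$ is non-abelian free. Now combine Proposition~\ref{prop:coupling} with Theorem~\ref{thm:ivanov}.
\end{proof}

\noindent The passage to arbitrary couplings is due to Furman \cite{Fur99a}; see also \cite{Kid10,BFS}. We recall the short argument.

\begin{thm}[Measure equivalence rigidity]\label{thm:me}
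Let $(\Sigma,\mu)$ be a coupling of $G$ with a countable group $\Gamma$. There are a homomorphism $\rho\colon\Gamma\to G$, with finite kernel and finite-index image, and a measurable map $\Phi\colon\Sigma\to G$, such that
$$\Phi((g,\gamma)x)=g\,\Phi(x)\,\rho(\gamma)^{-1}$$
for all $g\in G$, all $\gamma\in\Gamma$, and almost all $x$.
\end{thm}

\begin{proof}
The quotient of $\Sigma^2$ by the diagonal action of $\Gamma$ is a coupling of $G$ with itself. Theorem~\ref{thm:taut} thus gives a $\Gamma$-invariant map $\Psi\colon\Sigma^2\to G$ with $\Psi(gx,hy)=g\Psi(x,y)h^{-1}$. The map
$$\Xi(x,y,z)=\Psi(x,z)\,\Psi(y,z)^{-1}\,\Psi(x,y)^{-1}$$
is invariant under the diagonal action of $\Gamma$, and under the actions of $G$ on $y$ and on $z$. The quotient of $\Sigma^3$ by these three actions has finite measure. The remaining action of $G$, on $x$, preserves this measure and conjugates $\Xi$. So $\Xi$ pushes the measure forward to a finite conjugation-invariant measure on $G$, which must be supported at the identity. Hence $\Xi=1$ almost everywhere.

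Fix a generic $z$, and set $\Phi(x)=\Psi(x,z)$. Then $\Phi(gx)=g\Phi(x)$ and $\Psi(x,y)=\Phi(x)\Phi(y)^{-1}$ almost everywhere. Since $\Psi$ is $\Gamma$-invariant, $\Phi(\gamma x)^{-1}\Phi(x)$ is almost everywhere equal to a constant $\rho(\gamma)$. This gives the required identity, which shows that $\rho$ is a homomorphism.

The set $D=\Phi^{-1}(1)$ is a fundamental domain for $G$, so $0<\mu(D)<\infty$. It is invariant under $\ker\rho$, which is therefore finite. A fundamental domain for $\Gamma$ has measure
\begin{equation}\label{eq:covol}
\frac{[G:\rho(\Gamma)]}{|\ker\rho|}\,\mu(D),
\end{equation}
so the index is finite too.
\end{proof}

\subsection{Rigidity of actions}

\begin{cor}\label{cor:actions}
The group $G$ satisfies the conclusions of Theorem~\ref{thmintro:actions}.
\end{cor}

\begin{proof}
Popa and Vaes \cite{PV} proved that, for every action of a non-elementary hyperbolic group $G$ on $X$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy. By Singer's theorem \cite{Sin}, a $W^*$-equivalence between $G\acts X$ and $\Gamma\acts Y$ therefore gives an orbit equivalence.

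A stable orbit equivalence yields a coupling $\Sigma$ such that $\Sigma/\Gamma\cong X$ as $G$-spaces and $\Sigma/G\cong Y$ as $\Gamma$-spaces. For an orbit equivalence, the two fundamental domains have equal measure \cite[Section 3]{Fur99b}. Take $\rho$, $\Phi$, and $D$ as in the proof of Theorem~\ref{thm:me}. The group $\Gamma$ acts on $D$ through the elements $(\rho(\gamma),\gamma)$, and this action is conjugate to $\Gamma\acts Y$. Moreover, $\Phi$ descends to a $G$-equivariant map $X\to G/\rho(\Gamma)$, whose fibre over the trivial coset is $D/\ker\rho$. This says that $G\acts X$ is induced from $\rho(\Gamma)\acts Y/\ker\rho$.

That fibre is $\rho(\Gamma)$-invariant and has measure $1/[G:\rho(\Gamma)]$ in $X$. So $\rho$ is onto if finite-index subgroups are ergodic. For an orbit equivalence, \eqref{eq:covol} equals $\mu(D)$, and then $\rho$ is also injective. Hence the actions are conjugate.
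\end{proof}

\subsection{Algebraic rigidity}

\begin{cor}\label{cor:alg}
Every isomorphism $\iota\colon G'\to G''$ between finite-index subgroups of $G$ is the restriction of the conjugation by a unique element of $G$.
\end{cor}

\begin{proof}
The coset space $(G\times G)/\{(g,\iota(g)):g\in G'\}$, with the counting measure, is a coupling of $G$ with itself. Let $a$ be the image of the trivial coset under the map of Theorem~\ref{thm:taut}. Then $a=ga\iota(g)^{-1}$, that is, $\iota(g)=a^{-1}ga$ for all $g\in G'$. Uniqueness holds because non-trivial conjugacy classes are infinite, so that $G'$ has trivial centraliser.
\end{proof}

\section{Examples of large translation quotients}\label{sec:examples}
\noindent It remains to produce quotients satisfying Convention~\ref{conv}. We use the torsion-free case of a theorem of Minasyan, which extends work of Ol'shanskii \cite{Ols} from finite to quasiconvex subsets. It is stated in \cite{Min} for the subgroups that Ol'shanskii calls $G$-subgroups. In a torsion-free hyperbolic group, these are all the non-elementary subgroups \cite{Ols}.

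\begin{thm}[{\cite[Theorem 1]{Min}}]\label{thm:min}
Let $E$ be a torsion-free hyperbolic group, let $E_1,E_2\le E$ be non-elementary subgroups, and let $Q\subseteq E$ be a quasiconvex subset. Suppose that neither $E_1$ nor $E_2$ is contained in a set of the form $P_1Q^{-1}QP_2$, with $P_1,P_2\subset E$ finite. Then there is an epimorphism $\phi\colon E\to R$ onto a non-elementary, torsion-free hyperbolic group such that:
\begin{enumerate}
\item\label{m:onto} $\phi(E_1)=\phi(E_2)=R$;
\item\label{m:inj} $\phi$ is injective on $Q$, and maps quasiconvex subsets contained in $Q$ to quasiconvex subsets of $R$;
\item\label{m:conj} two elements of $Q$ with conjugate images are conjugate in $E$;
\item\label{m:cent} for $a\in Q$, the centraliser of $\phi(a)$ is the image of the centraliser of $a$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:exist}
For every torsion-free hyperbolic group $H$, there is a quotient $R=F/N$ which satisfies Convention~\ref{conv} and contains $H$ as a quasiconvex subgroup.
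\end{prop}

\begin{proof}
Let $K$ be a non-elementary, torsion-free hyperbolic group with property (T), such as a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$. Set
$$E=F*K*H,\qquad E_1=\pi_1(\Theta),\qquad E_2=K.$$
The group $E$ is torsion-free and hyperbolic. Since $E_1$ is free of rank $3$, both $E_1$ and $E_2$ are non-elementary.

The group $A_i$ acts cocompactly on $\beta_i$, and each vertex of $\wt Z$ lies in finitely many blocks. So there is a finite set $P\subset F$, containing $1$, such that for every $i$ each neighbour of $\beta_i$ has the form $ap\beta_j$, with $a\in A_i$ and $p\in P$. Let $A=\bigcup_iA_i$ and
$$Q=(AP)^4\cup H.$$
By thinness of triangles and quadrilaterals, finite unions and products of quasiconvex subsets containing $1$ are quasiconvex. Thus $Q$ is quasiconvex in $E$.

There is a retraction $E\to E_2$ which kills $F$ and $H$. There is also a retraction $E\to E_1$ which kills $K$ and $H$, and on $F$ is induced by collapsing the loops of $Z$. Both retractions kill $H$ and every $A_i$. So both map every set $P_1Q^{-1}QP_2$ to a finite set, and such a set contains neither $E_1$ nor $E_2$.

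Let $\phi\colon E\to R$ be given by Theorem~\ref{thm:min}, and let $N=F\cap\ker\phi$. By~\eqref{m:onto} we have $R=F/N$, condition~\ref{c:gen} holds, and $R$ has property (T), being a quotient of $K$. By~\eqref{m:inj}, the subgroups $H$ and $A_i$ embed as quasiconvex subgroups. This proves~\ref{c:hyp}.

To check~\ref{c:lt}, suppose that $n\in N$ moves some block by at most $3$. As $N$ is normal, we may assume that this block is $\beta_i$. Every block within distance $3$ of $\beta_i$ has the form $g\beta_j$ with $g\in(AP)^3$. The action preserves types, so $n\beta_i=g\beta_i$ for such a $g$. Then $n\in gA_i\subseteq Q$, and $n=1$ by~\eqref{m:inj}.

To check~\ref{c:conj}, let $a,a'\in F$ stabilise blocks, with $\phi(a)=\phi(a')$. By~\ref{c:lt} we may assume that both are non-trivial. They are conjugate to elements of $Q$, so~\eqref{m:conj} gives $h\in E$ with $a=ha'h^{-1}$. Now $\phi(h)$ commutes with $\phi(a')$. By~\eqref{m:cent}, applied to a conjugate of $a'$, there is $z\in E$ commuting with $a'$ such that $\phi(z)=\phi(h)$. The free factor $F$ is malnormal in $E$, so $h,z\in F$. Then $n=hz^{-1}$ lies in $N$, and $a=na'n^{-1}$.
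\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmintro:me} to~\ref{thmintro:alg}]
Take $R$ as in Proposition~\ref{prop:exist}, and let $G$ be the HNN extension of Section~\ref{sec:comb}. By Corollary~\ref{cor:hyp}, $G$ is non-elementary, torsion-free, and hyperbolic, and $H$ is quasiconvex in it. The rigidity statements are Theorem~\ref{thm:me} and Corollaries~\ref{cor:actions} and~\ref{cor:alg}.
\end{proof}

\noindent The freedom in the choice of $H$ has two consequences. First, taking $H$ of larger and larger cohomological dimension, we obtain infinitely many commensurability classes, and hence infinitely many measure equivalence classes, of superrigid hyperbolic groups. Second, we have the following.

\begin{cor}
If some torsion-free hyperbolic group is not residually finite, then some hyperbolic group is not measure equivalent to any residually finite group.
\end{cor}

\begin{proof}
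Let $H$ be such a group, and let $G$ be as in Theorem~\ref{thmintro:me}. Suppose that $\Gamma$ is residually finite and measure equivalent to $G$. Some finite-index subgroup of $\Gamma$ meets the finite kernel of $\Gamma\to G$ trivially, and so it embeds in $G$ with finite index. Then $G$ is residually finite, and hence so is $H$, a contradiction.
\end{proof}

\noindent A group $H$ as in the hypothesis is announced in the recent preprint \cite{OAI}. Nothing else in this paper depends on that result.

\section{Is the tree necessary?}\label{sec:questions}
\noindent Our groups surject onto a free group of rank $27$, so they do not have property (T). This is built into the method, since we recognise the conjugates of $R$ through the action on $T$.

\begin{questintro}
Is there an infinite hyperbolic group with property (T) which is superrigid for measure equivalence?
\end{questintro}

\noindent The groups $R$ of Convention~\ref{conv} are natural candidates. Theorem~\ref{thm:link} provides the combinatorial half of a proof, but we do not know how to recognise the subgroups $A_i$ inside a coupling of $R$ with itself. Since $\B$ was designed for the purpose, one can also ask about typical groups.

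\begin{questintro}
Are random groups, at some density below $1/2$, superrigid for measure equivalence asymptotically almost surely?
\end{questintro}

\end{document}
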